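\documentclass[12pt,oneside,reqno]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{col}[thm]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Cu}{\mathcal{C}}
\newcommand{\ML}{\mathcal{ML}}
\newcommand{\PML}{\mathcal{PML}}
\newcommand{\QD}{\mathcal{Q}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\SL}{\mathrm{SL}}

\begin{document}
\title{Weyl's theorem for simple closed geodesics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $S$ be a closed hyperbolic surface and $P$ a polynomial on $H_1(S,\R)$ with an irrational coefficient other than the constant term. We prove that the values of $P$ on the nonseparating simple closed geodesics, ordered by length, are uniformly distributed modulo one. The same holds for every topological type of closed geodesic that is not homologous to zero. The linear case is a Chebotarev theorem for Mirzakhani's count in flat torus bundles. We also prove that the mapping class group orbit of every flat torus connection with dense holonomy equidistributes. The proofs rest on a non-concentration theorem for the Teichm\"uller flow on bundles of tori.
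\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be a closed oriented surface of genus $g\ge 2$ with a hyperbolic metric $X$, and let $\Gamma$ be its mapping class group. Put
$$
H=H_1(S,\R),\qquad H_\Z=H_1(S,\Z),\qquad h=6g-6.
$$
For an oriented closed geodesic $\gamma$, let $\ell(\gamma)$ be its length and $[\gamma]\in H_\Z$ its homology class. The geodesics of the same \emph{type} as $\gamma_0$ are those in the orbit $\Gamma\gamma_0$. For example, the oriented nonseparating simple closed geodesics form one type. Mirzakhani \cite{m1,m2} proved that
\begin{equation}\label{eq_mirz}
|\{\gamma\in\Gamma\gamma_0:\ell(\gamma)\le L\}|\sim c_X(\gamma_0)L^h\quad\hbox{as}\quad L\to\infty,
\end{equation}
where $c_X(\gamma_0)>0$.

We ask whether the classes $[\gamma]$ of these geodesics obey Weyl's equidistribution theorem, as the set of all integer vectors does. For a real polynomial $P$ on $H$ and an interval $I\subseteq\R/\Z$, put
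$$
N_L(P,I)=|\{\gamma\in\Gamma\gamma_0:\ \ell(\gamma)\le L,\ P([\gamma])\bmod 1\in I\}|.
$$
Coefficients of polynomials are taken with respect to a basis of $H_\Z$.

\begin{thm}\label{th_weyl}
Suppose that $[\gamma_0]\ne0$ and that $P$ has an irrational coefficient other than the constant term. Then for every interval $I\subseteq\R/\Z$ of positive length,
$$
N_L(P,I)\sim c_X(\gamma_0)\,|I|\,L^{h}\quad\hbox{as}\quad L\to\infty.
$$
\end{thm}

If either hypothesis fails, $P([\gamma])$ takes finitely many values modulo one. So the theorem covers all cases in which equidistribution is possible. It requires no Diophantine condition.

For linear $P$, the number $P([\gamma])\bmod 1$ is the holonomy of a flat circle bundle along $\gamma$. When one averages over \emph{all} closed geodesics, equidistribution of holonomy is a classical analogue of the Chebotarev theorem; see Parry and Pollicott \cite{pp}, and also Phillips and Sarnak \cite{ps}. These works use zeta functions and the trace formula, which do not isolate a topological type. Within one type, finite holonomy is understood, because \eqref{eq_mirz} extends to subgroups of finite index in $\Gamma$ (see \cite{es}). The size of $[\gamma]$ for a typical simple closed geodesic was studied by Arana-Herrera and Honaryar \cite{ah}. To the best of my knowledge, the case of a given irrational holonomy has remained open, even for simple geodesics.

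The method also applies to the action of $\Gamma$ on the space of flat connections with structure group $(\R/\Z)^s$.

\begin{thm}\label{th_orbit}
Let $\gamma_0$ be a closed geodesic that fills $S$, and let $\rho:H_\Z\to(\R/\Z)^s$ be a homomorphism with dense image. Then the points
$$
\rho\circ\phi,\qquad \phi\in\Gamma,\quad \ell(\phi\gamma_0)\le L,
$$
become uniformly distributed in the torus $\mathrm{Hom}(H_\Z,(\R/\Z)^s)$ as $L\to\infty$.
\end{thm}

Forni and Goldman \cite{fg} proved mixing of the Teichm\"uller flow on bundles of flat connections. That is a statement on average over $\rho$, whereas Theorem \ref{th_orbit} concerns each $\rho$. Individual orbits on tori are known to equidistribute when $\phi$ is sampled by a random walk, by the work of Bourgain, Furman, Lindenstrauss and Mozes \cite{bflm} and of Benoist and Quint \cite{bq}. The counting measures above are not convolution powers, and we do not use these results. The way of sampling matters: Frisch and Vigdorovich \cite{fv} show that equidistribution on a torus does not pass from one generating random walk to all of them.

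Both theorems will be deduced from a property of the Teichm\"uller flow $a_t$ on the space $\QD$ of marked quadratic differentials of area one. For $d\ge1$, let $V_d\subseteq H^{\otimes d}$ be the space of symmetric tensors, and put
$$
\T_d=V_d/(V_d\cap H_\Z^{\otimes d}).
$$
The complex structure underlying $q\in\QD$ defines the Hodge inner product on $H$, and hence a norm $\|\cdot\|_q$ on $V_d$. For $x\in\T_d$, let $|x|_q$ be the least norm of a lift of $x$ to $V_d$. We define $\|\cdot\|_X$ and $|\cdot|_X$ in the same way.

\begin{thm}\label{th_nonconc}
Let $d\ge1$, and let $\sigma$ be a finite measure on $\QD$ that is absolutely continuous with respect to the Masur--Veech measure. Then
$$
\lim_{\varepsilon\to0}\ \sup_{x\in\T_d\setminus\{0\}}\ \limsup_{t\to\infty}\ \sigma\{q:|x|_{a_tq}<\varepsilon\}=0.
$$
\end{thm}

\noindent{\bf Remarks.}
\begin{enumerate}
\item[1.] The cancellation in Theorem \ref{th_weyl} comes from long progressions of Dehn twists, along which $P([\gamma])$ is a polynomial in one variable. The twisting curve depends on the length of the progression, and we have no control over the irrational number that enters the leading coefficient. This is why the supremum over $x$ in Theorem \ref{th_nonconc} is needed.

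\item[2.] The proof gives convergence on the space of geodesic currents (Proposition \ref{p_phase}). Hence $\ell$ may be replaced by any positive continuous homogeneous function of currents, and the values $P([\gamma])\bmod1$ are asymptotically independent of the direction of $\gamma$. We obtain no error term.

\item[3.] Studying a limit measure by means of unipotent elements, after showing that it avoids a singular set, is the scheme of Dani and Margulis \cite{dm}. In Theorem \ref{th_nonconc}, avoidance comes from a drift argument in the spirit of Eskin and Margulis \cite{em}; compare Avila and Forni \cite{af}. Subharmonicity of the logarithm of the Hodge norm goes back to Kontsevich and Forni \cite{f}, and random walks on $\SL(2,\R)$ were used as a substitute for geodesic rays by Chaika and Eskin \cite{ce}.
\end{enumerate}

Section \ref{sec_ex} contains some special cases. Section \ref{sec_basic} collects facts about currents and quadratic differentials, and Section \ref{sec_twist} produces the progressions of twists. In Section \ref{sec_main} we derive Theorems \ref{th_weyl} and \ref{th_orbit} from Theorem \ref{th_nonconc}. The latter is proved in Section \ref{sec_nonconc}, after a study of the Hodge norm in Section \ref{sec_hodge}.

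\section{Examples}\label{sec_ex}

Let $\mathcal S_L$ be the set of oriented nonseparating simple closed geodesics of length at most $L$.

\begin{enumerate}
\item[1.] If a closed $1$-form $\omega$ has an irrational period, then the numbers $\int_\gamma\omega$, $\gamma\in\mathcal S_L$, become uniformly distributed modulo one. More generally, we have the following Chebotarev theorem.

\begin{col}\label{c_cheb}
If $\rho:\pi_1(S)\to(\R/\Z)^s$ is a homomorphism with dense image, then the points $\rho(\gamma)$, $\gamma\in\mathcal S_L$, become uniformly distributed in $(\R/\Z)^s$.
\end{col}

\begin{proof}
The composition of $\rho$ with a nontrivial character has infinite image, so it lifts to a linear form on $H$ with an irrational coefficient. Apply Theorem \ref{th_weyl} and Weyl's criterion.
\end{proof}

\item[2.] Take $P(v)=\|v\|_X^2$. Unless the Hodge star of $X$ is a rational matrix, the squared Hodge norms of the geodesics in $\mathcal S_L$ become uniformly distributed modulo one.

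\item[3.] Simple closed geodesics satisfy a mean ergodic theorem.

\begin{col}
Let $U$ be a unitary representation of $H_\Z$ in which no nonzero vector is fixed by a subgroup of finite index. Then $|\mathcal S_L|^{-1}\sum_{\gamma\in\mathcal S_L}U([\gamma])\to0$ strongly.
\end{col}

\begin{proof}
Spectral measures of $U$ give no mass to the countably many characters of finite order. At any other character, the average tends to zero by Corollary \ref{c_cheb}. Use dominated convergence.
\end{proof}
\end{enumerate}

\section{Basic facts}\label{sec_basic}

Let $\Cu$ be the cone of geodesic currents on $S$, and $\ML\subset\Cu$ the cone of measured laminations \cite{b}. The intersection form $i$ is continuous, bilinear and $\Gamma$-invariant. The length $\ell$ extends to a continuous homogeneous function on $\Cu$, and the set $\{\ell\le1\}$ is compact. In particular, $i(\alpha,\beta)\le C\ell(\alpha)\ell(\beta)$.

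Let $m$ be the Thurston measure on $\ML$. It is $\Gamma$-invariant and has full support, and $m(rA)=r^hm(A)$. Therefore $m\{\ell=1\}=0$. Let $\bar m$ be the image in $\PML$ of the normalized restriction of $m$ to $\{\ell\le1\}$. The projective class of a lamination $\lambda$ is written $\bar\lambda$.

Call $\lambda\in\ML\setminus\{0\}$ \emph{generic} if every $\mu\in\ML$ with $i(\lambda,\mu)=0$ is a multiple of $\lambda$. These are the minimal, filling, uniquely ergodic laminations. Almost every lamination is generic \cite{ma}.

From now on, we fix a closed geodesic $\gamma_0$ and a subgroup $\Gamma_0$ of finite index in the stabilizer of the corresponding current. For Theorem \ref{th_weyl}, $\Gamma_0$ will be the stabilizer of the oriented geodesic. For Theorem \ref{th_orbit}, the stabilizer is finite and $\Gamma_0$ will be trivial. We use \eqref{eq_mirz} in the following form.

\begin{thm}[Mirzakhani \cite{m1,m2}; Erlandsson--Souto \cite{es}]\label{th_count}
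There is $\mathfrak c>0$ such that
$$
L^{-h}\sum_{\phi\in\Gamma/\Gamma_0}\delta_{\phi\gamma_0/L}\longrightarrow \mathfrak c\,m\quad\hbox{as}\quad L\to\infty
$$
in the weak-$*$ topology of Radon measures on $\Cu$.
\end{thm}

The horizontal and vertical foliations give a $\Gamma$-equivariant homeomorphism of $\QD$ onto the set of pairs $(\lambda,\xi)\in\ML^2$ such that $i(\lambda,\xi)=1$ and $i(\lambda,\mu)+i(\xi,\mu)>0$ for all nonzero $\mu\in\ML$ \cite{gm}. The group $\SL(2,\R)$ acts on $\QD$ and commutes with $\Gamma$. Put
$$
a_t=\begin{pmatrix}e^t&0\\0&e^{-t}\end{pmatrix},\qquad u_s=\begin{pmatrix}1&s\\0&1\end{pmatrix}.
$$
Then $a_t(\lambda,\xi)=(e^{-t}\lambda,e^t\xi)$. Since $i(\lambda,\xi)=1$, we may also use $(\bar\lambda,\xi)$ or $(\lambda,\bar\xi)$ as coordinates on $\QD$.

The Masur--Veech measure is invariant under $\Gamma$ and $\SL(2,\R)$. In these two systems of coordinates it is equivalent to $\bar m\times m$ and to $m\times\bar m$ (see \cite[\S2]{abem}). For a subgroup $\Gamma'$ of finite index in $\Gamma$, the quotient $\Gamma'\backslash\QD$ has finite measure, and the flow $a_t$ on it is mixing \cite{ma,v}. (The proof of ergodicity is Hopf's argument in the variables $\bar\lambda,\bar\xi$, which is the same for $\Gamma'$ as for $\Gamma$. Mixing then follows from the Howe--Moore theorem.) Thus, for every absolutely continuous probability measure $\sigma$ on $\QD$ and every Borel set $Z\subseteq\QD$,
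\begin{equation}\label{eq_mix}
\sigma\{q:a_tq\in\Gamma'Z\}\to\vol_{\Gamma'}(Z)\quad\hbox{as}\quad t\to\infty,
\end{equation}
where $\vol_{\Gamma'}(Z)$ is the normalized measure of the image of $Z$ in $\Gamma'\backslash\QD$.

The next two lemmas are variants of standard tools in curve counting; compare \cite{rs,es,es2}.

\begin{lem}\label{l_proper}
Let $\mathcal K\subset\Cu\times\ML$ be a compact set of pairs $(\alpha,\xi)$ with $\xi$ generic and $i(\alpha,\xi)>0$. There are $C,M>0$ such that:
\begin{enumerate}
\item[(a)] $\ell(\mu)\le C\big(i(\mu,\alpha)+i(\mu,\xi)\big)$ for all $\mu\in\ML$ and $(\alpha,\xi)\in\mathcal K$;
\item[(b)] $|\{\phi\in\Gamma:\phi z\in\mathcal K\}|\le M$ for all $z\in\Cu\times\ML$.
\end{enumerate}
\end{lem}

\begin{proof}
If $\mu\ne0$ and $i(\mu,\xi)=0$, then $\mu$ is a multiple of $\xi$, and $i(\mu,\alpha)>0$. So (a) follows by compactness.

If $(\alpha,\xi)$ and $\phi(\alpha,\xi)$ both lie in $\mathcal K$, then by (a),
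$$
\ell(\phi\mu)\le C\big(i(\mu,\alpha)+i(\mu,\xi)\big)\le C'\ell(\mu)\quad\hbox{for all }\mu\in\ML.
$$
Apply this to a finite filling system of simple closed curves. Their images have finitely many possibilities, and they determine $\phi$ up to finite ambiguity. Hence $\phi$ lies in a finite set that depends only on $\mathcal K$. This gives (b).
\end{proof}

\begin{lem}\label{l_cut}
There is $C_0>0$ such that for every generic $\xi$ there exists $\psi\in\Gamma_0$ with $\ell(\psi\xi)\le C_0\,i(\gamma_0,\xi)$.
\end{lem}

\begin{proof}
Since $\Gamma_0$ has finite index in the stabilizer of $\gamma_0$, it is enough to find $\psi$ in the stabilizer. Regard the image of $\gamma_0$ as a graph, adding a vertex if it is a circle. Cutting $S$ along it gives finitely many compact pieces, with marked points on every boundary component.

As $\xi$ is minimal and filling, its leaves are cut into disjoint compact arcs. The total transverse measure $\tau$ of these arcs satisfies $0<\tau\le i(\gamma_0,\xi)$. We discard the finitely many arcs that end at marked points. Each piece has only finitely many systems of disjoint, pairwise non-isotopic arcs, up to isotopies fixing the marked points and homeomorphisms fixing the boundary pointwise. Hence some homeomorphism $\psi$ of $S$, equal to the identity on the graph, takes every arc of $\xi$ into an isotopy class from a fixed finite list. Each image arc is then homotopic, with its endpoints fixed, to a path of length at most a constant $C$ independent of $\xi$.

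Take a leaf segment that consists of $n$ arcs, and close it by a path of bounded length to get a curve $\beta_n$. By unique ergodicity, $\tau\beta_n/n\to\xi$ in $\Cu$. Since $\ell(\psi\beta_n)\le Cn+O(1)$, we get $\ell(\psi\xi)\le C\tau$.
\end{proof}

Finally, write $e(t)=e^{2\pi\sqrt{-1}\,t}$, and let $\|t\|_{\R/\Z}$ be the distance from $t$ to $\Z$. We need Weyl's estimate for polynomials in one variable (see \cite[\S4]{gt}).

\begin{lem}\label{l_weyl}
For all $d\ge1$ and $\eta>0$ there is an integer $J$ with the following property. If $p(k)=\theta k^d+\cdots$ is a real polynomial of degree at most $d$, and $|\sum_{k=1}^Ke(p(k))|>\eta K$, then $\|j\theta\|_{\R/\Z}<J/K$ for some $1\le j\le J$.
\end{lem}

\section{Progressions of Dehn twists}\label{sec_twist}

Fix an oriented nonseparating simple closed curve $c$. Let $\langle\cdot,\cdot\rangle$ be the algebraic intersection form on $H$, and let $T$ be the Dehn twist about $c$, with the sign for which
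$$
Tv=v+\langle[c],v\rangle[c],\qquad v\in H.
$$
We show that every set of positive Thurston measure contains long progressions of twists. It is important that $\delta$ below does not depend on $K$.

\begin{pro}\label{p_twist}
Let $A\subseteq\ML$ be a Borel set with $m(A)>0$, and let $\Pi$ be a nonzero polynomial on $H$ with rational coefficients. There is $\delta>0$ such that for every $K\ge1$ there exist $\phi\in\Gamma$, $r\in(0,1)$ and a Borel set $E\subseteq\ML\cap\{\ell<r\}$ with
$$
\Pi(\phi[c])\ne0,\qquad m(E)\ge\delta r^h,\qquad \phi T^kE\subseteq A\quad\hbox{for }0\le k\le K.
$$
\end{pro}

\begin{proof}
We use the coordinates $(\lambda,\bar\xi)$ on $\QD$, in which $a_t(\lambda,\bar\xi)=(e^{-t}\lambda,\bar\xi)$. We first make the choices that do not depend on $K$.

After shrinking $A$, we may assume that it is compact and consists of generic laminations, and that there is a compact set $\Xi\subset\PML$ of generic classes, with $\bar m(\Xi)>0$, that contains no class of an element of $A$. Then $A\times\Xi$ is a compact subset of $\QD$ of positive measure.

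We may assume that $\Pi$ has integer coefficients. The orbit $\Gamma[c]$ consists of all primitive vectors, so it is Zariski dense in $H$. Choose $\phi_0$ with $\Pi(\phi_0[c])\ne0$ and an integer $n>|\Pi(\phi_0[c])|$. Let $\Gamma'$ be the kernel of the action of $\Gamma$ on $H_\Z/nH_\Z$. Then $\Pi(\phi[c])\ne0$ for all $\phi\in\phi_0\Gamma'$. Put
$$
2p_0=\vol_{\Gamma'}\big(\phi_0^{-1}(A\times\Xi)\big)>0.
$$
Choose a compact set $U\subset\ML\cap\{\ell<1\}$ with $m(U)>0$ and a compact neighborhood $\Xi_0$ of $\bar c$ such that $i(\mu,\xi)>0$ whenever $\mu\in U$ and $\bar\xi\in\Xi_0$. For such $\mu$ and $\bar\xi$, and for $t\ge0$, consider the condition
\begin{equation}\label{eq_hit}
(e^{-t}\phi\mu,\ \phi\bar\xi)\in A\times\Xi.
\end{equation}

\medskip
{\it Claim 1. There is $M$ such that, for each $\bar\xi\in\Xi_0$ and $t\ge0$, at most $M$ elements $\phi$ satisfy \eqref{eq_hit} for some $\mu\in U$.}
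\medskip

Fix $\mu_0\in U$, and normalize $\ell(\xi)=1$. The numbers $i(\mu,\xi)$ are then bounded above and below. If \eqref{eq_hit} holds, the pair $(e^{-t}\phi\mu,\,e^t\phi\xi/i(\mu,\xi))$ lies in the compact set $A\times\Xi\subset\QD$. So $e^t\phi\xi$ lies in a fixed compact set of generic laminations. By Lemma \ref{l_proper}(a),
$$
\ell(e^{-t}\phi\mu_0)\le C\Big(e^{-2t}i(\mu_0,\mu)+\frac{i(\mu_0,\xi)}{i(\mu,\xi)}\Big)\le C'.
$$
Also, $i(e^{-t}\phi\mu_0,e^t\phi\xi)=i(\mu_0,\xi)$ is bounded below. Thus $\phi(e^{-t}\mu_0,e^t\xi)$ lies in a fixed set to which Lemma \ref{l_proper}(b) applies. This proves Claim 1.

Now let $K$ be given. Choose an open neighborhood $A^+$ of $A$ in $\ML$ so small that $A^+\times\Xi\subset\QD$ and
\begin{equation}\label{eq_small}
\vol_\Gamma\big((A^+\setminus A)\times\Xi\big)<p_0/K.
\end{equation}

\medskip
{\it Claim 2. There are $t_0$ and a neighborhood $\Xi_1\subseteq\Xi_0$ of $\bar c$ such that, if \eqref{eq_hit} holds with $\mu\in U$, $\bar\xi\in\Xi_1$ and $t\ge t_0$, then $e^{-t}\phi T^k\mu\in A^+$ for $1\le k\le K$.}
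\medskip

Otherwise, for some fixed $k$, there are counterexamples $(\phi_j,\mu_j,\bar\xi_j,t_j)$ with $t_j\to\infty$ and $\bar\xi_j\to\bar c$. Put
$$
\lambda_j=e^{-t_j}\phi_j\mu_j,\qquad \lambda_j'=e^{-t_j}\phi_jT^k\mu_j,
$$
and let $\zeta_j$ be the multiple of $\phi_j\xi_j$ with $i(\lambda_j,\zeta_j)=1$. We may assume that $(\lambda_j,\zeta_j)\to(\lambda,\zeta)$, where $\lambda\in A$. Since $i(T^k\mu,c)=i(\mu,c)>0$ on the compact set $U$,
$$
i(\lambda_j',\zeta_j)=\frac{i(T^k\mu_j,\xi_j)}{i(\mu_j,\xi_j)}\to1,\qquad
i(\lambda_j',\lambda_j)=e^{-2t_j}i(T^k\mu_j,\mu_j)\to0.
$$
By Lemma \ref{l_proper}(a), the sequence $\lambda_j'$ is bounded. Each limit point $\lambda'$ satisfies $i(\lambda',\lambda)=0$ and $i(\lambda',\zeta)=1$. As $\lambda$ is generic, $\lambda'=\lambda$. Hence $\lambda_j'\in A^+$ for large $j$, a contradiction. This proves Claim 2.

Choose $(\mu,\bar\xi)\in U\times\Xi_1$ at random, according to the normalized restriction of $m\times\bar m$. Each point $(T^k\mu,\bar\xi)$ has an absolutely continuous law on $\QD$. By \eqref{eq_mix} and \eqref{eq_small}, for large $t>0$ the following two statements hold together with probability greater than $p_0$:
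\begin{enumerate}
\item[1.] condition \eqref{eq_hit} holds for some $\phi\in\phi_0\Gamma'$;
\item[2.] none of the points $a_t(T^k\mu,\bar\xi)$, $1\le k\le K$, lies in $\Gamma((A^+\setminus A)\times\Xi)$.
\end{enumerate}
In this case, Claim 2 gives $e^{-t}\phi T^k\mu\in A$ for $0\le k\le K$. By Fubini's theorem, for some $\bar\xi$ the set of such $\mu$ has measure at least $p_0m(U)$. By Claim 1, a single $\phi$ serves for a subset $U'$ of measure at least $\delta=p_0m(U)/M$. Take $r=e^{-t}$ and $E=rU'$.
\end{proof}

\section{Proof of Theorems \ref{th_weyl} and \ref{th_orbit}}\label{sec_main}

In this section we assume Theorem \ref{th_nonconc}. For $\mathcal E\subseteq\Gamma/\Gamma_0$, put
$$
\operatorname{dens}(\mathcal E)=\limsup_{L\to\infty}L^{-h}\,|\{\phi\in\mathcal E:\ell(\phi\gamma_0)\le L\}|.
$$
Let $\T_d^*$ be the set of $\Gamma_0$-fixed points of infinite order in $\T_d$. It is stable under multiplication by positive integers. We first transfer Theorem \ref{th_nonconc} from the flow to the counting problem.

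\begin{lem}\label{l_vector}
The function $\delta_1(\varepsilon)=\sup_{x\in\T_d^*}\operatorname{dens}\{\phi:|\phi x|_X<\varepsilon\}$ tends to zero as $\varepsilon\to0$.
\end{lem}

\begin{proof}
Let $\lambda_0$ be generic. Choose a compact set $A$ of generic laminations that has positive measure and contains no multiple of $\lambda_0$. Then $\lambda_0$ has a compact neighborhood $O$ in $\Cu$ such that $i>0$ on $O\times A$. Let $C$ and $M$ be given by Lemma \ref{l_proper} for $O\times A$, and put
$$
B=\{\xi\in\ML:\ \ell(\xi)\le C_0\max\nolimits_{O\times A}i\}.
$$
For $x\in\T_d^*$, define
\begin{align*}
\Phi_L&=\{\phi\in\Gamma:\ \phi\gamma_0/L\in O,\ |\phi x|_X<\varepsilon\},\\
E_L&=\{\xi\in B:\ L\phi\xi\in A\hbox{ for some }\phi\in\Phi_L\}.
\end{align*}
The set $\Phi_L$ is a union of cosets of $\Gamma_0$. If $\phi\in\Phi_L$ and $\zeta\in A$, then $i(\gamma_0,\phi^{-1}\zeta/L)=i(\phi\gamma_0/L,\zeta)$. By Lemma \ref{l_cut}, we can change $\phi$ within its coset so that $\phi^{-1}\zeta/L\in B$. Thus, for every coset in $\Phi_L$,
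$$
m(A)\le L^h\sum_{\phi\ \mathrm{in\ the\ coset}}m\{\xi\in B:L\phi\xi\in A\}.
$$
Sum over the cosets, and apply Lemma \ref{l_proper}(b) to the pairs $(\gamma_0/L,L\xi)$. This gives
\begin{equation}\label{eq_unfold}
L^{-h}\,|\Phi_L/\Gamma_0|\le \frac{M}{m(A)}\,m(E_L).
\end{equation}

Let $\sigma=\bar m\times m|_B$, regarded as a measure on $\QD$ in the coordinates $(\bar\lambda,\xi)$. Suppose that $q=(\lambda,\xi)$ satisfies $\xi\in E_L$ and $i(\lambda,\gamma_0)\le L^2$. Take $\phi$ as in the definition of $E_L$, and put $t=\log L$. Then $\phi a_tq=(\phi\lambda/L,L\phi\xi)$, and Lemma \ref{l_proper}(a) gives
$$
\ell(\phi\lambda/L)\le C\big(L^{-2}i(\lambda,\gamma_0)+i(\lambda,\xi)\big)\le2C.
$$
So $\phi a_tq$ belongs to the set
$$
\{(\lambda',\xi'):\ \ell(\lambda')\le2C,\ \xi'\in A,\ i(\lambda',\xi')=1\},
$$
which is a compact subset of $\QD$ because $A$ consists of generic laminations. It follows that $|x|_{a_tq}=|\phi x|_{\phi a_tq}<C'\varepsilon$, where $C'$ depends only on $O$, $A$ and $d$. Since $\sigma\{i(\lambda,\gamma_0)>L^2\}\to0$,
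$$
\limsup_{L\to\infty}m(E_L)\le\limsup_{t\to\infty}\sigma\{q:|x|_{a_tq}<C'\varepsilon\}.
$$
By Theorem \ref{th_nonconc}, the upper limit of the left side of \eqref{eq_unfold} therefore tends to zero with $\varepsilon$, uniformly in $x$.

The interiors of finitely many such sets $O$ cover $\{\ell\le1\}$, apart from a compact set of arbitrarily small measure $\eta$. By Theorem \ref{th_count}, that set contributes at most $\mathfrak c\eta$ to $\delta_1(\varepsilon)$. The lemma follows.
\end{proof}

Define a linear form $\chi$ on $V_d$ by $\chi(v^{\otimes d})=\langle[c],v\rangle^d$. It is nonzero and takes integer values on $V_d\cap H_\Z^{\otimes d}$, so it defines a character $\chi:\T_d\to\R/\Z$. The next step replaces the origin of $\T_d$ by the kernel of $\chi$. It uses Furstenberg's device \cite{fu} of choosing a subspace of least dimension with positive mass.

\begin{lem}\label{l_scalar}
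The function $\delta_2(\varepsilon)=\sup_{x\in\T_d^*}\operatorname{dens}\{\phi:\|\chi(\phi x)\|_{\R/\Z}<\varepsilon\}$ tends to zero as $\varepsilon\to0$.
\end{lem}

\begin{proof}
Suppose that $\delta_2(\varepsilon)>\delta_0>0$ for all $\varepsilon$. Put $\mathcal B=\{\ell<1\}\subset\Cu$. For each $n$, we can choose $x_n\in\T_d^*$, and then $L_n\ge n$, so that the measure
$$
\nu_n=L_n^{-h}\sum_{\phi\in\Gamma/\Gamma_0}\delta_{(\phi\gamma_0/L_n,\ \phi x_n)}
$$
on $\Cu\times\T_d$ satisfies
\begin{align}
\nu_n\big(\overline{\mathcal B}\times\{x:\|\chi(x)\|_{\R/\Z}\le 1/n\}\big)&\ge\delta_0,\label{eq_n1}\\
\nu_n\big(\mathcal B\times\{x:|jx|_X<1/k\}\big)&\le\delta_1(1/k)+1/n\quad\hbox{for }1\le j,k\le n.\label{eq_n2}
\end{align}
Indeed, for a suitable $x_n$, \eqref{eq_n1} holds for arbitrarily large values of $L_n$, while \eqref{eq_n2} holds for all large values.

Let $\nu$ be a weak-$*$ limit point of the $\nu_n$. It is $\Gamma$-invariant, and it projects to $\mathfrak c\,m$ by Theorem \ref{th_count}. For a rational subspace $W\subseteq V_d$, let $Z_W$ be the image of $W+V_d(\Q)$ in $\T_d$. Then $Z_W\cap Z_{W'}=Z_{W\cap W'}$, and $Z_0$ is the torsion subgroup. By \eqref{eq_n1}, $\nu(\mathcal B\times Z_W)>0$ when $W$ is the kernel of the linear form $\chi$. By \eqref{eq_n2} and Lemma \ref{l_vector}, $\nu(\mathcal B\times Z_0)=0$. Choose $W$ of least dimension with $\nu(\mathcal B\times Z_W)>0$. Then $0\ne W\ne V_d$.

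For any rational subspace $W'$, let $p_{W'}$ be the density, with respect to $\mathfrak c\,m$, of the projection of $\nu|_{\Cu\times Z_{W'}}$. Then $p_{\phi W'}(\phi\lambda)=p_{W'}(\lambda)$ almost everywhere. If $W_1,\ldots,W_K$ are distinct and have the same dimension as $W$, the minimality of $W$ gives
\begin{equation}\label{eq_sum}
p_{W_1}+\cdots+p_{W_K}\le1\quad\hbox{almost everywhere on }\mathcal B.
\end{equation}
Choose $\eta>0$ so that $A=\{p_W\ge\eta\}$ has positive measure.

For $v\in H$, define $N_v\in\mathfrak{sp}(H)$ by $N_vw=\langle v,w\rangle v$. These elements span $\mathfrak{sp}(H)$, which acts irreducibly on $V_d$. Hence the condition $N_vW\subseteq W$ is a nontrivial system of rational polynomial equations in $v$. Let $\Pi$ be a nonzero polynomial from this system.

Apply Proposition \ref{p_twist} with $K>1/\eta$ to obtain $\phi$ and $E\subseteq\mathcal B$. Since $\Pi(\phi[c])\ne0$, the element $N_{[c]}$ does not preserve $\phi^{-1}W$. Neither does the unipotent operator $T^k=\exp(kN_{[c]})$, for any $k\ne0$. So the subspaces $W_k=T^{-k}\phi^{-1}W$ are distinct. But for almost all $\mu\in E$,
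$$
p_{W_k}(\mu)=p_W(\phi T^k\mu)\ge\eta,\qquad 1\le k\le K.
$$
This contradicts \eqref{eq_sum}.
\end{proof}

Call a function $F:\Gamma/\Gamma_0\to\R/\Z$ \emph{admissible} if there are integers $d,n_0\ge1$ and a nonzero rational polynomial $\Pi$ on $H$ with the following property. For every $\phi$ with $\Pi(\phi[c])\ne0$ there is $x\in\T_d^*$ such that, for all $\psi\in\Gamma/\Gamma_0$, the function
$$
k\mapsto F(\phi T^{n_0k}\psi)
$$
is, modulo one, a real polynomial of degree at most $d$ whose coefficient of $k^d$ is $\chi(\psi x)$.

\begin{pro}\label{p_phase}
If $F$ is admissible, then the complex measures
$$
\omega_L=L^{-h}\sum_{\psi\in\Gamma/\Gamma_0}e(F(\psi))\,\delta_{\psi\gamma_0/L}
$$
tend to zero in the weak-$*$ topology as $L\to\infty$.
\end{pro}

\begin{proof}
By Theorem \ref{th_count}, the family $\omega_L$ is locally bounded, and a limit along a sequence $L_n\to\infty$ has the form $w\cdot m$ with $w$ bounded. Suppose that $w\ne0$. Then there are $\beta>0$ and a complex number $z$ of modulus one such that $A=\{\operatorname{Re}(zw)\ge\beta\}$ has positive measure. Let $\delta$ be given by Proposition \ref{p_twist} for $A$ and $\Pi$. Choose $\eta>0$, then $J$ as in Lemma \ref{l_weyl}, and then $K$ by Lemma \ref{l_scalar}, so that
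\begin{equation}\label{eq_choice}
\eta\,\mathfrak c\,m\{\ell\le1\}+J\delta_2(J/K)<\beta\delta.
\end{equation}
Let $\phi$, $r$ and $E$ be given by Proposition \ref{p_twist}, with $n_0K$ in place of $K$. Let $x\in\T_d^*$ correspond to $\phi$.

The average over $1\le k\le K$ of the images of $\omega_{L_n}$ under $(\phi T^{n_0k})^{-1}$ is
$$
\omega_n'=L_n^{-h}\sum_{\psi\in\Gamma/\Gamma_0}G(\psi)\,\delta_{\psi\gamma_0/L_n},\quad\hbox{where}\quad
G(\psi)=\frac1K\sum_{k=1}^Ke\big(F(\phi T^{n_0k}\psi)\big).
$$
These measures converge to $w'\cdot m$, where $w'(\mu)=\frac1K\sum_kw(\phi T^{n_0k}\mu)$. On $E$ we have $|w'|\ge\beta$. Total variation on an open set is lower semicontinuous, so
\begin{equation}\label{eq_lower}
\liminf_{n\to\infty}|\omega_n'|\{\ell<r\}\ge\beta\, m(E)\ge\beta\delta r^h.
\end{equation}
On the other hand, Lemma \ref{l_weyl} shows that $|G(\psi)|\le\eta$ unless $\|\chi(\psi(jx))\|_{\R/\Z}<J/K$ for some $j\le J$. Since $jx\in\T_d^*$,
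$$
\limsup_{n\to\infty}|\omega_n'|\{\ell<r\}\le r^h\big(\eta\,\mathfrak c\,m\{\ell\le1\}+J\delta_2(J/K)\big).
$$
This contradicts \eqref{eq_choice} and \eqref{eq_lower}.
\end{proof}

Since $m\{\ell=1\}=0$, Proposition \ref{p_phase} and Theorem \ref{th_count} imply that for admissible $F$,
\begin{equation}\label{eq_cancel}
\sum_{\psi\in\Gamma/\Gamma_0,\ \ell(\psi\gamma_0)\le L}e(F(\psi))=o(L^h).
\end{equation}
To check admissibility, we use the following observation. If a polynomial $R$ on $H$ has an irrational coefficient, then there is a nonzero rational polynomial $\Pi$ such that
\begin{equation}\label{eq_irr}
R(v)\notin\Q\quad\hbox{whenever}\quad v\in H_\Z\hbox{ and }\Pi(v)\ne0.
\end{equation}
Indeed, write $R=\Pi_0+\sum_{j\ge1}\theta_j\Pi_j$, where the $\Pi_j$ are rational polynomials and $1,\theta_1,\theta_2,\ldots$ are linearly independent over $\Q$. Take for $\Pi$ a nonzero $\Pi_j$ with $j\ge1$.

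\begin{proof}[Proof of Theorem \ref{th_weyl}]
Let $\Gamma_0$ be the stabilizer of the oriented geodesic $\gamma_0$, and put $v_0=[\gamma_0]$. The hypothesis on $P$ is inherited by its nonzero integer multiples. By Weyl's criterion, \eqref{eq_mirz} and \eqref{eq_cancel}, it suffices to show that $F(\psi)=P(\psi v_0)$ is admissible.

Let $P_d$ be the homogeneous part of $P$ of highest degree that has an irrational coefficient. Then $d\ge1$. Let $n_0$ be a common denominator for the coefficients of the parts of higher degree, and let $\Pi$ be given by \eqref{eq_irr} for $R=P_d$. With $v=\psi v_0$,
$$
F(\phi T^{n_0k}\psi)=P\big(\phi v+n_0k\langle[c],v\rangle\,\phi[c]\big).
$$
Modulo one, the parts of degree greater than $d$ do not depend on $k$. What remains is a polynomial in $k$ of degree at most $d$, and its coefficient of $k^d$ is
$$
n_0^dP_d(\phi[c])\,\langle[c],v\rangle^d=\chi(\psi x),\quad\hbox{where}\quad x=n_0^dP_d(\phi[c])\,v_0^{\otimes d}\in\T_d.
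$$
The point $x$ is fixed by $\Gamma_0$. Since $v_0\ne0$, it has infinite order when $\Pi(\phi[c])\ne0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th_orbit}]
Take $\Gamma_0$ trivial, and write $\rho=(\rho_1,\ldots,\rho_s)$. The value at $\rho\circ\psi$ of a nontrivial character of the torus has the form $F(\psi)=\sum_j\rho_j(\psi v_j)$, where the $v_j\in H_\Z$ are not all zero. Then
$$
F(\phi T^k\psi)=F(\phi\psi)+k\chi(\psi x),\quad\hbox{where}\quad x=\sum_j\rho_j(\phi[c])\,v_j\in\T_1.
$$
One of the coordinates of $x$ equals $\theta(\phi[c])$, where $\theta$ is a fixed nontrivial integer combination of the $\rho_j$. As $\rho$ has dense image, $\theta$ lifts to a linear form with an irrational coefficient. By \eqref{eq_irr}, $F$ is admissible with $d=n_0=1$. Now use \eqref{eq_cancel} and Weyl's criterion.
\end{proof}

\section{The Hodge norm on symmetric tensors}\label{sec_hodge}

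Fix $d\ge1$. For $b\in\SL(2,\R)$, the affine map from $q$ to $bq$ has dilatation $\|b\|^2$, where $\|b\|$ is the operator norm. It changes Dirichlet integrals by at most this factor. Hence
\begin{equation}\label{eq_lip}
\big|\log\|y\|_{bq}-\log\|y\|_q\big|\le d\log\|b\|,\qquad y\in V_d\setminus\{0\}.
\end{equation}
For $z=s+\sqrt{-1}\,e^{-2t}$ in the upper half plane, put
$$
f_{q,y}(z)=\log\|y\|_{a_tu_sq}.
$$
The Riemann surface underlying $a_tu_sq$ depends holomorphically on $z$; these surfaces form the Teichm\"uller disc of $q$. Its center is $z_0=\sqrt{-1}$.

\begin{lem}\label{l_sub}
Every function $f_{q,y}$ is subharmonic. There exists $q\in\QD$ such that $\Delta f_{q,y}(z_0)>0$ for all $y\ne0$.
\end{lem}

\begin{proof}
Regard the Siegel space as the space of complex structures $I$ on $H$ that are compatible with the symplectic form. A tangent vector at $I$ is an element $Y\in\mathfrak{sp}(H)$ that anticommutes with $I$. Such a $Y$ is symmetric for the Hodge inner product, both on $H$ and on $V_d$. Up to sign, the complex structure of the Siegel space is $Y\mapsto IY$.

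Along the geodesic $e^{\tau Y}Ie^{-\tau Y}$, the norm of $y$ is $\|e^{-\tau Y}y\|$. Thus the Hessian of the function $I\mapsto\log\|y\|$ is
$$
\operatorname{Hess}(Y,Y)=2\,\frac{\|Yy\|^2\|y\|^2-(Yy,y)^2}{\|y\|^4}\ge0,
$$
with equality only if $y$ is an eigenvector of $Y$. The period map is holomorphic and the Siegel space is K\"ahler. Therefore
$$
\Delta f_{q,y}=\operatorname{Hess}(Y,Y)+\operatorname{Hess}(Y',Y'),
$$
where $Y$ is the derivative of the period map with respect to $\operatorname{Re}z$, and $Y'=IY\in\mathfrak{sp}(H)$. This proves the first statement.

There is an orthonormal basis $e_1,Ie_1,\ldots,e_g,Ie_g$ of $H$ with $Ye_j=\alpha_je_j$ and $\alpha_j\ge0$. We claim that $q$ can be chosen so that, at $z_0$, the $\alpha_j$ are positive and distinct. A tangent vector to Teichm\"uller space is a linear functional $\Lambda$ on holomorphic quadratic differentials, and every nonzero tangent vector is tangent to a Teichm\"uller disc. By Rauch's variational formula (see \cite[Appendix A]{it}), the $\alpha_j$ are proportional to the singular values of the symmetric form $(\omega,\omega')\mapsto\Lambda(\omega\omega')$ on holomorphic $1$-forms. Choose $g$ points, with local coordinates, at which the evaluations of holomorphic $1$-forms are linearly independent. Let $\Lambda=\sum_j\tau^j\mathrm{ev}_j$, where $\mathrm{ev}_j$ is evaluation at the $j$-th point. The singular values are comparable to $\tau,\tau^2,\ldots,\tau^g$, with constants independent of $\tau\in(0,1)$. Taking $\tau$ small proves the claim.

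Fix such a $q$. Let $H_j$ be the plane spanned by $e_j$ and $Ie_j$. Write
$$
I=\sum_jI_j,\qquad Y=\sum_j\alpha_jY_j,\qquad Y'=\sum_j\alpha_jY_j',
$$
where $I_j$, $Y_j$ and $Y'_j=I_jY_j$ form a basis of $\mathfrak{sl}(H_j)$. Then $[Y,Y']=-2\sum_j\alpha_j^2I_j$, and $(\operatorname{ad}[Y,Y'])^2$ multiplies $Y_j$ and $Y_j'$ by $-16\alpha_j^4$. These numbers are distinct, so $Y$ and $Y'$ generate the Lie algebra $\mathfrak l=\bigoplus_j\mathfrak{sl}(H_j)$.

If $\Delta f_{q,y}(z_0)=0$, the line $\R y$ is invariant under $Y$ and $Y'$, hence under $\mathfrak l$. As $\mathfrak l$ is semisimple, it annihilates $y$. Regard $y$ as a homogeneous polynomial of degree $d$ on $H^*$. It is invariant under $\prod_j\SL(H_j)$, which has a dense orbit in $H^*$. So $y$ is constant, and $y=0$.
\end{proof}

Let $s$ be a Cauchy random variable centered at zero with scale $1-e^{-2}$. Define
\begin{equation}\label{eq_drift}
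D(q)=\min_{y\in V_d\setminus\{0\}}\E\,\log\frac{\|y\|_{a_1u_sq}}{\|y\|_q}.
\end{equation}
By \eqref{eq_lip} and dominated convergence, $D$ is a bounded continuous function on $\Gamma\backslash\QD$.

\begin{lem}\label{l_drift}
The function $D$ is nonnegative, and its integral over $\Gamma\backslash\QD$ is positive.
\end{lem}

\begin{proof}
Let $\Omega=\{\operatorname{Im}z>e^{-2}\}$. The law of $s+\sqrt{-1}\,e^{-2}$ is the harmonic measure of $\Omega$ seen from $z_0$. Let $u$ be the Poisson integral of the values of $f_{q,y}$ on $\partial\Omega$. Then the expectation in \eqref{eq_drift} equals $u(z_0)-f_{q,y}(z_0)$.

By \eqref{eq_lip}, both $f_{q,y}$ and $u$ are $O(\log(2+|z|))$ on $\Omega$. The function $f_{q,y}-u$ is subharmonic and vanishes on $\partial\Omega$, so it is nonpositive by the Phragm\'en--Lindel\"of principle. If it vanishes at $z_0$, it vanishes identically, and $f_{q,y}$ is harmonic. By Lemma \ref{l_sub}, it follows that $D\ge0$ everywhere and $D>0$ at some point. The Masur--Veech measure has full support, so the integral is positive.
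\end{proof}

\section{Proof of Theorem \ref{th_nonconc}}\label{sec_nonconc}

Let $\sigma_0$ be the normalized restriction of the Masur--Veech measure to a fundamental domain of $\Gamma$ in $\QD$. Let $q_0$ have law $\sigma_0$, and let $s_0,s_1,\ldots$ be independent copies of $s$, independent of $q_0$. Put $q_{j+1}=a_1u_{s_j}q_j$. Then
\begin{equation}\label{eq_walk}
q_n=a_nu_{S_n}q_0,\qquad S_n=\sum_{j<n}e^{-2j}s_j,
\end{equation}
and $S_n$ is a Cauchy variable with scale $1-e^{-2n}$. Thus the walk at time $n$ corresponds to the single time $t=n$ of the flow, and no averaging over $t$ will be needed.

The process $(\Gamma q_j,s_j)$ is stationary. It is also ergodic. Indeed, the Markov operator on $L^2(\Gamma\backslash\QD)$ is an average of the unitary operators $a_1u_s$. By strict convexity, a function that it fixes is fixed by almost all of them. By continuity it is fixed by $a_1$, so it is constant by mixing.

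\begin{lem}\label{l_tight}
For every $\eta>0$ there is $\varepsilon>0$ such that for all $x\in\T_d\setminus\{0\}$,
$$
\limsup_{n\to\infty}\mathbb P\big(|x|_{q_n}<\varepsilon\big)\le\eta.
$$
\end{lem}

\begin{proof}
Let $\mathcal F_j$ be the $\sigma$-algebra generated by $q_0,s_0,\ldots,s_{j-1}$. Choose an $\mathcal F_j$-measurable lift $y_j$ of $x$ of least norm at $q_j$. Let $r_j$ be the least norm at $q_j$ of a nonzero vector in $V_d\cap H_\Z^{\otimes d}$. Put
\begin{align*}
W_j&=-\log|x|_{q_j},&Z_j&=\log\|y_j\|_{q_{j+1}}-\log\|y_j\|_{q_j},\\
\Delta_j&=d\log\|a_1u_{s_j}\|,&R_j&=\log(2/r_j)+\Delta_j.
\end{align*}
The $\Delta_j$ are identically distributed and have moments of all orders. By \eqref{eq_lip} and \eqref{eq_drift},
\begin{equation}\label{eq_cond}
|Z_j|\le\Delta_j,\qquad \E(Z_j\mid\mathcal F_j)\ge D(q_j).
\end{equation}
Every lift of $x$ other than $y_j$ has norm at least $r_j/2$ at $q_j$, and hence norm at least $e^{-R_j}$ at $q_{j+1}$. So $W_{j+1}\le\max(W_j-Z_j,R_j)$. By induction,
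\begin{equation}\label{eq_iter}
W_n\le\max\Big(W_0-\sum_{0\le j<n}Z_j,\ \max_{1\le k\le n}\Big(R_{n-k}-\sum_{n-k<j<n}Z_j\Big)\Big).
\end{equation}

Let $3\kappa$ be the mean of $D$, which is positive by Lemma \ref{l_drift}. We claim that there is $b>0$, independent of $n$ and $x$, such that with probability at least $1-\eta$ the following inequalities hold for all $1\le k\le n$:
\begin{gather}
\sum_{n-k\le j<n}D(q_j)\ge2\kappa k-b,\qquad R_{n-k}\le\kappa k+b,\label{eq_stat}\\
\sum_{n-k\le j<n}\big(Z_j-\E(Z_j\mid\mathcal F_j)\big)\ge-\kappa k-b.\label{eq_mart}
\end{gather}

The variables in \eqref{eq_stat} depend only on the stationary process, and not on $x$. Extend this process to all $j\in\Z$. By the ergodic theorem, $k^{-1}\sum_{-k\le j<0}D(q_j)\to3\kappa$ almost surely. The increments of the stationary sequence $\log r_j$ are bounded by $\Delta_j$, so they are integrable. Hence $k^{-1}\log r_{-k}$ converges almost surely, and the limit is zero because it is zero in probability. Also $\Delta_{-k}/k\to0$ almost surely. Thus $R_{-k}/k\to0$. By stationarity, the probability that \eqref{eq_stat} fails for some $k$ tends to zero as $b\to\infty$, uniformly in $n$.

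The left side of \eqref{eq_mart} is a sum of $k$ martingale differences bounded by $\Delta_j+\E\Delta_j$. By Burkholder's inequality, its fourth moment is at most $Ck^2$, with $C$ independent of $n$ and $x$. The probability that \eqref{eq_mart} fails for some $k$ is therefore at most
$$
\sum_{k\ge1}\frac{Ck^2}{(\kappa k+b)^4},
$$
which tends to zero as $b\to\infty$. This proves the claim.

When \eqref{eq_stat} and \eqref{eq_mart} hold, \eqref{eq_cond} gives $\sum_{n-k\le j<n}Z_j\ge\kappa k-2b$ for $0\le k\le n$. Then by \eqref{eq_iter},
$$
W_n\le\max(W_0-\kappa n+2b,\ 3b+\kappa).
$$
Since $x\ne0$, the variable $W_0$ is finite. Hence $\limsup_n\mathbb P(W_n>3b+\kappa)\le\eta$, and we take $\varepsilon=e^{-3b-\kappa}$.
\end{proof}

It remains to pass from the walk to the flow. Put $\sigma_1=\int_0^1(u_s)_*\sigma_0\,ds$. For $n\ge1$, the density of $S_n$ is at least $1/10$ on $[0,1]$. By \eqref{eq_lip} and \eqref{eq_walk}, for $n\le t<n+1$,
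$$
\sigma_1\{q:|x|_{a_tq}<\varepsilon\}\le10\,\mathbb P\big(|x|_{q_n}<e^d\varepsilon\big).
$$
So Lemma \ref{l_tight} gives the conclusion of Theorem \ref{th_nonconc} for $\sigma_1$. Replacing $x$ by $\phi^{-1}x$ gives it for each translate $\phi_*\sigma_1$, $\phi\in\Gamma$.

The sum of all these translates is a positive multiple of the Masur--Veech measure. Therefore every finite absolutely continuous measure is a limit, in total variation, of measures that are dominated by multiples of finite sums of translates. The conclusion of the theorem is preserved under finite sums, domination and limits in total variation. This completes the proof of Theorem \ref{th_nonconc}, and with it the proofs of Theorems \ref{th_weyl} and \ref{th_orbit}.

\end{document}
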